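\documentclass[11pt,reqno]{amsart}

\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ztwo}{\mathbb Z/2}
\newcommand{\cI}{\mathcal I}
\newcommand{\cY}{\mathcal Y}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Mono}{\operatorname{Mon}}
\renewcommand{\Re}{\operatorname{Re}}
\setlist[enumerate,1]{label=\textup{(\roman*)},leftmargin=2.4em}

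\title[$\mathbb Z/2$-harmonic 1-forms from twisted cylindrical ends]
{$\mathbb Z/2$-Harmonic 1-Forms from Twisted Cylindrical Ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chen and He proved that two knots lying in disjoint balls of a closed
connected oriented three-manifold form the branching set of a
nondegenerate $\Ztwo$-harmonic 1-form for some smooth metric.
We give a short, self-contained proof.
We equip the link complement with cylindrical ends on which the slowest
decaying harmonic mode is $z^{3/2}$ rather than $z^{1/2}$, take a
harmonic 1-form, and discard the faster modes.
The argument applies to every link whose complement has nonzero twisted
first cohomology.
In particular, a link in $S^3$ occurs for some metric exactly when its
determinant is zero.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

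A $\Ztwo$-harmonic 1-form is a harmonic 1-form that is defined up to
sign and vanishes where it branches.
Taubes found such forms as limits of divergent sequences of
$\mathrm{PSL}_2(\C)$ connections \cite{TaubesPSL,TaubesZero}.
They are hard to construct.
Hodge theory provides $L^2$ harmonic forms branched along a given link,
but their potentials have expansions
\[
  \Re\bigl(A(t)z^{1/2}+B(t)z^{3/2}\bigr)+\cdots
\]
in a normal coordinate $z$, and one needs the whole function $A$ to
vanish \cite{Donaldson}.
The form is called nondegenerate when, in addition, $B$ has no zeros.

Several methods are known for removing $A$.
Taubes--Wu \cite{TaubesWu} and He \cite{HeZ3} impose a symmetry of
order three.
Salm \cite{Salm} inserts long cylindrical necks around the link and
applies Donaldson's Nash--Moser deformation theory; see also
\cite{ChenHeSalm}.
Chen--He--Yan \cite{ChenHeYan} extend Calabi's intrinsic harmonicity
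theorem \cite{Calabi} to two-valued forms, so that one may build a
closed form first and look for the metric afterwards.
By this last method Chen and He obtained the following existence
theorem.
Here $Z$ is the zero set and $\Mono(\cI)\subset Z$ is the set where the
form branches; the definitions are in Section~\ref{sec:preliminaries}.

\begin{theorem}[{Chen--He \cite[Theorem~1.5]{ChenHe}}]\label{thm:main}
Suppose that $K_0$ and $K_1$ are smooth knots in the interiors of two
disjoint smooth closed balls in a closed connected oriented
three-manifold $M$.
For some smooth metric on $M$ there is a nondegenerate $\Ztwo$-harmonic
1-form $(Z,\cI,\alpha)$ with $\Mono(\cI)=K_0\sqcup K_1$, whose remaining
zeros are finitely many ordinary Morse zeros.
\end{theorem}

For $M=S^3$ this refutes the conjecture that no metric on $S^3$ admits a
$\Ztwo$-harmonic 1-form \cite[Conjecture~1.6]{HeWentworthZhang};
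see also \cite{HeParker}.
Our purpose is to give a simpler proof of Theorem~\ref{thm:main}.
The other theorems of \cite{ChenHe} are separate constructions on $\R^3$
and $B^3$, and are not treated here.

The proof in \cite{ChenHe} builds odd functions on branched covers of the
two balls.
It connects their positive and negative regions by handles, cancels
their local extrema, and uses Reeb graphs to find a transverse loop
through every regular point.
It then appeals to the intrinsic harmonicity theorem
\cite[Theorem~3.11]{ChenHeYan}.
We need none of these steps, and we need no deformation theory.
The only topological input is one nonzero cohomology class, so the same
argument gives a stronger statement.

\begin{theorem}\label{thm:general}
Let $L$ be a nonempty smooth link in a closed connected oriented
three-manifold $M$.
Let $\cI\to M\setminus L$ be a flat real line bundle with structure group
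$\{\pm1\}$ and holonomy $-1$ around every meridian.
Then every nonzero class in $H^1(M\setminus L;\cI)$ contains a form that
is a nondegenerate $\Ztwo$-harmonic 1-form for some smooth metric on $M$.
Its monodromy locus is $L$, and its remaining zeros are finitely many
ordinary Morse zeros.
\end{theorem}

On $S^3$ this is a converse to the obstruction found by Haydys
\cite{Haydys}.

\begin{corollary}\label{cor:sphere}
A nonempty smooth link in $S^3$ is the monodromy locus of a nondegenerate
$\Ztwo$-harmonic 1-form for some smooth metric if and only if its
determinant is zero.
\end{corollary}

The idea is to give a punctured tube around each component of $L$ the
flat cylindrical metric
\begin{equation}\label{eq:cylinder}
  ds^2+\bigl(d\varphi+\tfrac23\,d\theta\bigr)^2+\tfrac1{36}\,d\theta^2,
  \qquad z=e^{-s+i\varphi},
\end{equation}
where $\theta$ is the coordinate along the component.
Because of the twist $\frac23d\theta$, the mode $e^{i\theta}z^{3/2}$
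decays more slowly than every mode with angular part $e^{i\varphi/2}$.
A generic harmonic 1-form on $M\setminus L$ is therefore asymptotic to a
nondegenerate model.
We cut off the remainder by an explicit formula.
The model stays harmonic when the end is closed up, by conformal
invariance in two dimensions.

The closest earlier work is \cite{Salm}, from which we take the use of
cylindrical necks and of a generically nonzero Fourier coefficient.
Those necks are untwisted, so the mode $z^{1/2}$ has to be removed by
varying the cohomology class.
This requires $\dim H^1(M\setminus L;\cI)>2b_0(L)$.
The twist in \eqref{eq:cylinder} removes that hypothesis.
It can be viewed as a local substitute for the global symmetry of order
three in \cite{HeZ3}, and it is the new ingredient here.
Absorbing a cutoff error into the metric is the method of
\cite{Calabi,ChenHeYan,ChenHe}, and a remark in the introduction of
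\cite{ChenHeSalm} proposes using it with cylindrical models in place of
the Nash--Moser theorem.
Generic Morse zeros were obtained by Honda \cite{Honda} for ordinary
harmonic forms and by Chen \cite{Chen} for nondegenerate
$\Ztwo$-harmonic forms.
Our version uses the duality argument behind the Lax--Malgrange
approximation theorem \cite{Lax,Malgrange}.
No result of these papers is assumed in the proofs of
Theorems~\ref{thm:main} and~\ref{thm:general}.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{\texorpdfstring{$\Ztwo$}{Z/2}-harmonic 1-forms}

We use the definition of \cite[Definition~2.1]{ChenHe}, specialized to
closed manifolds.

\begin{definition}\label{def:harmonic}
Let $(M,g)$ be a closed connected Riemannian three-manifold, let
$Z\subsetneq M$ be closed, and let $\cI\to M\setminus Z$ be a flat real
line bundle with structure group $\{\pm1\}$.
For $\alpha\in\Omega^1(M\setminus Z;\cI)$, the triple $(Z,\cI,\alpha)$ is
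a \emph{$\Ztwo$-harmonic 1-form} if
\begin{enumerate}
  \item $d\alpha=0$ and $d^*\alpha=0$;
  \item $|\alpha|$ extends to a continuous function on $M$ with zero
  set $Z$;
  \item $\nabla\alpha\in L^2(M\setminus Z)$;
  \item for some $C,\delta>0$, all $p\in Z$ and all small $r$, we have
  $\int_{B_r(p)}|\alpha|^2\le Cr^{3+\delta}$.
\end{enumerate}
\end{definition}

The \emph{monodromy locus} $\Mono(\cI)$ is the set of points of $Z$ with
no neighborhood on which $\cI$ is trivial.
The other points of $Z$ are \emph{ordinary zeros}.
Such a zero is \emph{Morse} if $\alpha$ meets the zero section
transversely there, that is, if a local primitive has nondegenerate
Hessian.
The form is \emph{nondegenerate} if $\Mono(\cI)$ is a smooth link along
which $\alpha$ has local primitives
$\Re(B(t)\zeta^{3/2})+O(|\zeta|^{5/2})$ with $B$ nowhere zero.
Here $t$ is arclength and $\zeta$ is a complex normal coordinate.

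We write $\Delta=\diver\nabla$, and $\alpha^\sharp$ for the vector field
dual to $\alpha$.
Besides basic elliptic theory, we use two classical results.
\begin{itemize}[leftmargin=2em]
  \item \emph{Unique continuation} \cite{Aronszajn}.
  A harmonic function on a connected Riemannian manifold that vanishes on
  a nonempty open set vanishes identically.
  Applied to local primitives, this gives the same statement for closed
  and coclosed $\cI$-valued 1-forms.
  \item \emph{Parametric transversality}
  \cite[Chapter~2, \S3]{GuilleminPollack}.
  If a smooth finite-dimensional family of sections of a vector bundle
  is, as a whole, transverse to the zero section, then so is almost every
  member.
\end{itemize}

\subsection{Metric realization}

The following piece of linear algebra goes back to Calabi \cite{Calabi};
compare \cite[Theorem~2.6]{ChenHe}.
The formula for $A$ below is the BFGS update familiar from optimization.

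\begin{lemma}\label{lem:metric}
Let $(X,g)$ be an oriented Riemannian three-manifold and let $S\subset X$
be closed.
Let $\alpha$ be a closed $\cI$-valued 1-form and $V$ an $\cI$-valued
vector field on $X$ such that
\[
  \diver_gV=0,\qquad
  \alpha(V)>0\ \text{ on }S,\qquad
  V=\alpha^\sharp\ \text{ on }X\setminus S.
\]
Then $\alpha$ is harmonic for a smooth metric that equals $g$ on
$X\setminus S$.
\end{lemma}

\begin{proof}
On the open set $\{\alpha(V)>0\}$ define a symmetric endomorphism of $TX$
by
\[
  A\xi=\xi-\frac{\alpha(\xi)}{|\alpha|^2}\,\alpha^\sharp
          +\frac{g(V,\xi)}{\alpha(V)}\,V .
\]
It is unchanged when $(\alpha,V)$ is replaced by $(-\alpha,-V)$, and
$A\alpha^\sharp=V$.
We have $g(A\xi,\xi)\ge0$, with equality only if $\xi$ is both parallel
to $\alpha^\sharp$ and orthogonal to $V$, that is, only if $\xi=0$.
Where $V=\alpha^\sharp$, the endomorphism $A$ is the identity, so it
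extends smoothly to $X$ by the identity.
The metric $g'=(\det A)\,g(A^{-1}\cdot,\cdot)$ has volume form
$(\det A)\vol_g$, and the $g'$-dual of $\alpha$ is $V/\det A$.
Hence $*_{g'}\alpha=\iota_V\vol_g$, which is closed.
\end{proof}

\section{Harmonic 1-forms on the link complement}\label{sec:complement}

Let $M,L,\cI$ be as in Theorem~\ref{thm:general}, put $X=M\setminus L$,
and fix a nonzero class in $H^1(X;\cI)$.

\subsection{The twisted ends}

Choose disjoint tubular neighborhoods of the components of $L$, with
coordinates $(\theta,z)\in\R/2\pi\Z\times\{|z|<2\}$, and write
$z=e^{-s+i\varphi}$.
Changing a framing by one reverses the holonomy of $\cI$ along the
longitude, so we may assume that this holonomy is trivial.
Sections of $\cI$ over a punctured tube are then functions that are
$2\pi$-periodic in $\theta$ and $2\pi$-antiperiodic in $\varphi$.

Let $E_j=\{s\ge0\}\cong[0,\infty)\times T^2$ be the end of $X$ at the
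$j$th component of $L$.
Let $X_0$ be the closure of $X\setminus\bigcup_jE_j$.
It is a compact connected deformation retract of $X$, and we extend $s$
by zero over it.
Fix a metric $g_0$ on $X$ that equals \eqref{eq:cylinder} on every end.
All norms and operators refer to $g_0$ until we change the metric in
Section~\ref{sec:closed}.

On each tube put $\zeta=e^{2i\theta/3}z$.
This function is defined up to a cube root of unity, and $(\theta,\zeta)$
are local coordinates.
On $E_j$ we have
\begin{equation}\label{eq:zeta}
  g_0=\frac{|d\zeta|^2}{|\zeta|^2}+\frac{d\theta^2}{36},
  \qquad
  \zeta^{3/2}=e^{-3s/2}e^{i\psi},
  \qquad
  \psi:=\tfrac32\varphi+\theta .
\end{equation}
In particular, $\zeta^{3/2}$ is a well-defined section of $\cI\otimes\C$.

Let $\nabla_T$ and $\Delta_T$ be the gradient and Laplacian of the tori
$\{s=\mathrm{const}\}$.
The sections $e^{i(m\varphi+k\theta)}$, with $m\in\frac12+\Z$ and
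$k\in\Z$, form an orthogonal basis of eigensections of $-\Delta_T$.
Since
\[
  m\,d\varphi+k\,d\theta
  =m\bigl(d\varphi+\tfrac23d\theta\bigr)+2(3k-2m)\,\tfrac16d\theta,
\]
the eigenvalues are
\[
  \lambda_{m,k}^2=m^2+4(3k-2m)^2,\qquad \lambda_{m,k}>0.
\]
If the integer $3k-2m$ is nonzero, then $\lambda_{m,k}>2$.
If it is zero, then $k$ is odd and $\lambda_{m,k}=\frac32|k|$.
Thus
\begin{equation}\label{eq:gap}
  \lambda_{m,k}=\tfrac32\ \text{ for }(m,k)=\pm(\tfrac32,1),
  \qquad
  \lambda_{m,k}>2\ \text{ otherwise}.
\end{equation}

A smooth $L^2$ harmonic section $u$ of $\cI$ over $E_j$ is a sum of the
modes $e^{-\lambda_{m,k}s}e^{i(m\varphi+k\theta)}$, with rapidly
decreasing coefficients.
By \eqref{eq:gap}, there is a number $c_j(u)\in\C$, depending linearly on
$u$, such that
\begin{equation}\label{eq:expansion}
  u=\Re\bigl(c_j(u)\,\zeta^{3/2}\bigr)+w,
  \qquad \Delta w=0,
  \qquad |\nabla^nw|=O(e^{-2s})\ \text{ for all }n\ge0 .
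\end{equation}
Moreover, for $c\in\C$,
\begin{equation}\label{eq:size}
  \bigl|d\Re(c\,\zeta^{3/2})\bigr|=\tfrac32|c|\,e^{-3s/2}.
\end{equation}

\subsection{The harmonic representative}

Sections $f\in C_c^\infty(X;\cI)$ satisfy
$\int f^2\le C\int|df|^2$.
On the ends this follows from \eqref{eq:gap}.
On $X_0$ it follows from Rellich's lemma, because $\cI$ has no nonzero
parallel section there.
By the Riesz representation theorem, each $f\in C_c^\infty(X;\cI)$
therefore has a unique solution $Gf$ of $\Delta Gf=f$ in the
$W^{1,2}$-closure of $C_c^\infty(X;\cI)$.
The operator $G$ is symmetric and satisfies $G\Delta f=f$.
By elliptic regularity it is continuous from $C_c^\infty$ to $C^\infty$.

On a punctured tube, translation by $2\pi$ in $\varphi$ is homotopic to
the identity and acts on $\cI$-valued forms by $-1$.
Hence every closed $\cI$-valued form is exact there.
Subtracting the differential of a cut-off primitive, we can represent our
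class by a form $\alpha_0$ supported in the interior of $X_0$.
Then
\[
  \alpha_1=\alpha_0-dG(\diver\alpha_0^\sharp)
\]
is harmonic.
It is not exact on the deformation retract $X_0$, so we can choose a
closed ball $D$ in the interior of $X_0$ on which $\alpha_1$ has no zeros.

\subsection{A generic perturbation}

Let $\cY$ be the space of smooth $\cI$-valued vector fields supported in
$D$.
For $Y\in\cY$ define
\[
  v_Y=G(\diver Y),\qquad
  \alpha_Y=\alpha_1+dv_Y,\qquad
  V_Y=\alpha_Y^\sharp-Y .
\]
Then $\diver V_Y=0$, and $V_Y=\alpha_Y^\sharp$ outside $D$.
On every end, $\alpha_Y$ is the differential of the $L^2$ harmonic
section $u_Y=v_Y-G(\diver\alpha_0^\sharp)$.

\begin{lemma}\label{lem:duality}
\leavevmode
\begin{enumerate}
  \item For each $j$, the linear map $Y\mapsto\Re c_j(v_Y)$ is nonzero.
  \item For each $x\in X\setminus D$, the linear map $Y\mapsto dv_Y(x)$ is
  onto $T_x^*X\otimes\cI_x$.
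\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu$ be an $\cI$-valued distribution with compact support disjoint
from $D$, and suppose that $\langle\mu,v_Y\rangle=0$ for all $Y\in\cY$.
Define a distribution $\Gamma$ by
$\langle\Gamma,f\rangle=\langle\mu,Gf\rangle$.
Then $\Delta\Gamma=\mu$, and $\langle\Gamma,\diver Y\rangle=0$ for all
$Y\in\cY$.
Thus $d\Gamma=0$ in the interior of $D$.
By unique continuation, $d\Gamma=0$ on the component $\Omega$ of
$X\setminus\supp\mu$ containing $D$.
In both cases below $\Omega$ contains a meridian, so $\Gamma=0$ on
$\Omega$.

(i) Take $\mu=b(s)\cos\psi$ on $E_j$, where $b\ge0$ is a nonzero smooth
function supported in $(1,2)$.
Then $\langle\mu,v_Y\rangle$ is a fixed positive multiple of
$\Re c_j(v_Y)$.
If this is always zero, then $\Gamma=G\mu\in L^2$ vanishes for $s<1$.
The function $y(s)=\int_{\{s\}\times T^2}\Gamma\cos\psi$ then vanishes for
$s<1$ and solves $y''=\frac94y+Cb$ with $C>0$.
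So $y$ grows exponentially, which contradicts $\Gamma\in L^2$.

(ii) If the map is not onto, there is a nonzero
$\xi\in T_xX\otimes\cI_x$ with $dv_Y(\xi)=0$ for all $Y$.
Take $\langle\mu,f\rangle=df(\xi)$.
Then $\Gamma$ is supported at $x$, so it is a finite combination of
derivatives of $\delta_x$.
By ellipticity, $\Delta\Gamma$ is either zero or of order at least two.
But $\Delta\Gamma=\mu$ has order one.
\end{proof}

\begin{proposition}\label{prop:generic}
There is $Y\in\cY$ such that
\begin{enumerate}
  \item $\alpha_Y(V_Y)>0$ on $D$;
  \item $c_j(u_Y)\neq0$ for every $j$;
  \item $\alpha_Y$ has finitely many zeros, all of them Morse.
\end{enumerate}
\end{proposition}

\begin{proof}
In any finite-dimensional subspace of $\cY$, conditions (i) and (ii) are
open, and (i) holds at $Y=0$.
By Lemma~\ref{lem:duality}(i), there is such a subspace on which each of
the finitely many affine functions $\Re c_j(u_Y)$ is nonconstant.
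Hence some $Y_0$ satisfies (i) and (ii).

By \eqref{eq:expansion} and \eqref{eq:size}, the function
$e^{3s/2}|\alpha_{Y_0}|$ has a positive limit along each end.
The zero set of $\alpha_{Y_0}$ is therefore compact, and it misses $D$
by~(i).
Let $O$ be an open neighborhood of it with compact closure in
$X\setminus D$.
Then $e^{3s/2}|\alpha_{Y_0}|$ has a positive lower bound on
$X\setminus O$.

By Lemma~\ref{lem:duality}(ii) and compactness of $\overline O$, there is
a finite-dimensional subspace $F\subset\cY$ containing $Y_0$ on which
$Y\mapsto dv_Y(x)$ is onto for every $x\in O$.
By \eqref{eq:expansion}, we have $e^{3s/2}|dv_Y|\le C\|Y\|$ on $X$ for
$Y\in F$.
So for all $Y\in F$ near $Y_0$, conditions (i) and (ii) hold and the zeros
of $\alpha_Y$ form a compact subset of $O$.
By parametric transversality, these zeros are Morse for almost every such
$Y$.
They are then isolated, and hence finite in number.
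\end{proof}

\section{Nondegenerate \texorpdfstring{$\Ztwo$}{Z/2}-harmonic 1-forms on
closed three-manifolds}\label{sec:closed}

\subsection{Closing the ends}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Fix $Y$ as in Proposition~\ref{prop:generic}.
On each end, use \eqref{eq:expansion} to write $u_Y=u_*+w$, where
$u_*=\Re(c\,\zeta^{3/2})$ and $c=c_j(u_Y)\neq0$.

\textbf{Step 1.} We remove the remainder $w$.
Put $W=\int_s^\infty w\,ds$.
Then $|\nabla_TW|=O(e^{-2s})$, and since $w$ is harmonic,
\[
  \Delta_TW=-\int_s^\infty\partial_s^2w\,ds=\partial_sw .
\]
Fix a smooth function $\chi_0$ equal to $1$ on $(-\infty,0]$ and to $0$ on
$[1,\infty)$.
For $R>0$ set $\chi(s)=\chi_0(s-R)$.
On each end define
\[
  \alpha=d(u_*+\chi w),\qquad
  V=\nabla u_*+\chi\nabla w-\chi'\,\nabla_TW,
\]
and put $(\alpha,V)=(\alpha_Y,V_Y)$ on $X_0$.
These are smooth on $X$, and $\alpha-\alpha_Y=d((\chi-1)w)$ is exact, so
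$\alpha$ lies in the given class.
The field $V$ is divergence free, because on the ends
\[
  \diver V=\chi'\,\partial_sw-\chi'\,\Delta_TW=0 .
\]

On the collars $\{R\le s\le R+1\}$, both $\alpha^\sharp$ and $V$ equal
$\nabla u_*+O(e^{-2R})$, while $|\nabla u_*|$ is comparable to $e^{-3R/2}$
by \eqref{eq:size}.
Fix $R$ so large that $\alpha(V)>0$ on these collars.
Outside $D$ and the collars we have $V=\alpha^\sharp$.
Lemma~\ref{lem:metric} now gives a metric $g$ on $X$ for which $\alpha$ is
harmonic, with $g=g_0$ for $s>R+1$.
The form $\alpha$ has no zeros for $s\ge R$ and equals $\alpha_Y$ for
$s<R$.
So it has finitely many zeros in $X$, all of them Morse.

\textbf{Step 2.} We extend the metric over $L$.
Choose a smooth positive function $a(r)$ on $[0,1]$ that equals $1$ near
$r=0$ and equals $r^{-2}$ for $r\ge e^{-R-2}$.
On the solid tori $\{|z|<e^{-R-1}\}$ redefine
\[
  g=a(|\zeta|)\,|d\zeta|^2+\tfrac1{36}d\theta^2
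   =a(|z|)\,\bigl|dz+\tfrac{2i}3z\,d\theta\bigr|^2+\tfrac1{36}d\theta^2 .
\]
By \eqref{eq:zeta}, this agrees with the old metric for
$|z|\ge e^{-R-2}$.
The second expression shows that $g$ is a smooth metric on all of $M$.
The first shows that, on these solid tori, $g$ is locally the product of a
line and a conformal metric on the $\zeta$-plane.
There $\alpha=d\Re(c\,\zeta^{3/2})$, and the real part of a holomorphic
function of $\zeta$ is harmonic for every such product.
Hence $\alpha$ is $g$-harmonic on $X$.

\textbf{Step 3.} We check Definition~\ref{def:harmonic}.
Let $Z$ be the union of $L$ and the zeros of $\alpha$ in $X$, and restrict
$\cI$ and $\alpha$ to $M\setminus Z$.
Near $L$, with $t=\theta/6$, we have exactly
\[
  g=dt^2+|d\zeta|^2,\qquad \alpha=d\Re(c\,\zeta^{3/2}),\qquad c\neq0 .
\]
Thus $|\alpha|_g=\frac32|c|\,|\zeta|^{1/2}$ and
$|\nabla\alpha|_g=O(|\zeta|^{-1/2})$ there, while $\alpha$ is smooth on
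$X$.
This gives (ii) and (iii).
It also gives $|\alpha|_g\le C\dist(\cdot,Z)^{1/2}$, and hence (iv) with
$\delta=1$.
The holonomy of $\cI$ shows that $\Mono(\cI)=L$, and the displayed formula
shows that $\alpha$ is nondegenerate.
\end{proof}

\subsection{Two knots in disjoint balls}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $B_i$ be the ball containing $K_i$, and put $L=K_0\sqcup K_1$.
The group $H_1(B_i\setminus K_i;\Z)\cong\Z$ is generated by a meridian, so
$B_i\setminus K_i$ carries a flat real line bundle with meridian holonomy
$-1$.
It is trivial on the sphere $\partial B_i$.
Extending the two bundles trivially gives $\cI\to M\setminus L$.
By Theorem~\ref{thm:general}, it suffices to find a closed $\cI$-valued
1-form that is not exact.

Let $N\cong S^2\times[0,1]$ be a collar of $\partial B_0$ disjoint from
$L$, and let $e$ be a parallel unit section of $\cI|_N$.
Let $f$ be a smooth function on $N$ equal to $0$ near one boundary sphere
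and to $1$ near the other.
Extend $df\otimes e$ by zero to a closed form on $M\setminus L$, and
suppose that it equals $dh$.
Then $h$ is parallel on the two components of $M\setminus(L\cup N)$.
Each of them contains a meridian, so $h$ vanishes on both.
The section $h-fe$ is parallel on $N$, yet it equals $0$ on one boundary
sphere and $-e$ on the other.
This is a contradiction.
\end{proof}

\subsection{The case of \texorpdfstring{$S^3$}{S3}}

\begin{proof}[Proof of Corollary~\ref{cor:sphere}]
Meridians generate $H_1(S^3\setminus L;\Z)$, so there is a unique $\cI$
with holonomy $-1$ around all of them.
Let $\Sigma$ be the double cover of $S^3$ branched along $L$.
The tubes around the branch set and their boundary tori have no
anti-invariant real cohomology.
By Mayer--Vietoris, $H^1(S^3\setminus L;\cI)$ is therefore the
anti-invariant part of $H^1(\Sigma;\R)$.
The invariant part is $H^1(S^3;\R)=0$.
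Hence $H^1(S^3\setminus L;\cI)\cong H^1(\Sigma;\R)$, and this group is
nonzero exactly when $\det L=0$ \cite[Corollary~9.2]{Lickorish}.
Theorem~\ref{thm:general} now proves sufficiency.

Necessity is due to Haydys \cite{Haydys}, and we recall the reason.
Suppose that a $\Ztwo$-harmonic 1-form with monodromy locus $L$ equals
$du$ on $S^3\setminus L$.
Since $du$ is bounded and $u$ changes sign around each meridian,
$|u|=O(\dist(\cdot,L))$.
Stokes' theorem outside shrinking tubes around $L$ then gives
$\int|du|^2=0$, which is impossible.
So $H^1(S^3\setminus L;\cI)\neq0$.
\end{proof}

\end{document}
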